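\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex
plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\MM}{{\mathsf M}}
\newcommand{\TT}{{\mathsf T}}
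\newcommand{\xx}{{\mathsf x}}
\newcommand{\gm}{{\mathbb G}_m}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{\mathsf{Per}}}
\newcommand{\per}{\operatorname{\mathsf{per}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Fedosov quantization over an arbitrary ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bezrukavnikov and Kaledin classified the quantizations of an admissible
symplectic variety in characteristic $0$ by their periods. We prove
that the classification holds over every commutative ring once $h^n$ is
replaced with $h^n/M(n)$, where $M(n)$ is Minkowski's bound for the
order of a finite subgroup of $GL_n(\Z)$. We find all the systems of
denominators for which this is true, and Minkowski's is the smallest.
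We also find the exact denominators of the canonical quantization of
affine varieties, and we show that a projective variety can be quantized
with no denominators away from finitely many primes.
\end{abstract}

\tableofcontents

\section*{Introduction}

Consider the torus with coordinates $u$, $w$ and symplectic form
$d\log w\wedge d\log u$. It is quantized by the relation $wu=(1+h)uw$,
which makes sense over $\Z$. The period of this quantization is
$h/\log(1+h)$ times the class of the form, while the quantization with
constant period is $wu=e^huw$. So the passage between quantizations
and periods costs denominators, even if the variety has none. The
subject of this paper is what these denominators are for a general
symplectic variety.

In characteristic $0$ the classification of quantizations is well
understood. For $C^\infty$-manifolds it goes back to De Wilde--Lecomte
\cite{DWL}, Fedosov \cite{F} and Deligne \cite{D}. Nest and Tsygan
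\cite{NT} treated complex manifolds. Bezrukavnikov and Kaledin
\cite[Theorem 1.8]{BK} treated algebraic varieties, under a
cohomological assumption which they call admissibility. Their theorem
says that quantizations exist, that they are determined by their periods
in $H^2_{DR}(X)[[h]]$, and that the periods are parametrized by the
first term of the Hodge filtration.

In characteristic $p>2$ there is a theory of a different kind, begun in
\cite{BK2} and developed by Bogdanova, Kubrak, Travkin and Vologodsky
\cite{BV,BKTV}. It deals with a special class of quantizations, the
Frobenius-constant ones, and it requires the symplectic form to be
locally exact. The introduction to \cite{BK2} asks for a theory which
would cover compact varieties and mixed characteristic. Non-commutative
deformations over $p$-adic rings have also been studied from other
points of view, see \cite{So,SV}.

\bigskip

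We show that the characteristic $0$ hypothesis can be removed from the
theorem of \cite{BK}, with no condition on the form or on the
quantization. What has to change is the ring of power series: it must be
spanned by $h^n/M(n)$, where
\[
M(0),\,M(1),\,M(2),\ldots\;=\;1,\ 2,\ 24,\ 48,\ 5760,\ 11520,\ 2903040,\ldots
\]
are the Minkowski numbers. Over $\Q$ this changes nothing, and one
recovers the original theorem. Over $\Z$ the result is optimal, for every
$n$ and at every prime. The proof also allows $h$ to be a
small $p$-adic number, and it then classifies non-formal deformations.

\bigskip

We owe the outline of the argument to \cite{F} and \cite{BK}: one
describes a quantization by its flat bundle of jets, and the period is
the obstruction to lifting this bundle to a central extension. The use of
jets with divided powers comes from crystalline cohomology \cite{BO}.
The new difficulty is that the structure group and its central extension
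are obtained by exponentiating Lie algebras, which cannot be done over
$\Z$. We write elements of the group as symbols $e^{S/h}$ instead, in
the spirit of generating functions (compare \cite{CDF}). The group law
becomes a sum over connected Feynman graphs. The symmetries of a graph
with $n$ loops act on its first homology $\Z^n$, and this is how
Minkowski's theorem enters.

\section{Statements and definitions.}

\subsection{Notation.}
By a \emph{manifold} over a commutative ring $k$ we mean a smooth separated
$k$-scheme $X$ of finite presentation and constant relative dimension.
Forms, derivations and de Rham cohomology are taken relative to $k$. A
closed non-degenerate $2$-form $\Omega$ defines a Poisson bracket, which
we normalize by $\Omega(\xi_a,\xi_b)=\{a,b\}$, where $\xi_a=\{a,-\}$.
``Torsion'' always means $\Z$-torsion.

Put $H^i_F(X)=H^i(X,\Omega^{\geq1}_X)$, and let
\[
\rho^i:H^i_{DR}(X)\to H^i(X,\calo_X)
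\]
be the natural map. Following \cite{BK}, we call $X$ \emph{admissible} if
$\rho^1$ and $\rho^2$ are onto. Then $H^2_F(X)$ is the kernel of
$\rho^2$. A \emph{retraction} is a map $P:H^2_{DR}(X)\to H^2_F(X)$ with
$P(0)=0$ and $P(a+b)=P(a)+b$ for $b\in H^2_F(X)$. Retractions always
exist, and a linear splitting of the embedding is one.

\subsection{Denominators.}
A \emph{scale} is a subring of $\Q[h]$ of the form
\[
B=\bigoplus_{n\geq0}B_n,\qquad B_n=\Z\cdot h^n/b_n,
\]
where the $b_n$ are positive integers. For a $k$-module $L$ we put
\[
L[[h]]_B=\prod_{n\geq0}L\otimes B_n,\qquad
L[[h]]^+_B=\prod_{n\geq1}L\otimes B_n .
\]
If $k\supset\Q$, then $k[[h]]_B=k[[h]]$ for every $B$.

\begin{defn}
A scale $B$ is \emph{crystalline} if $h^{p-1}/p\in B$ for every prime
$p$, and $t^n/n!\in B$ for every $t\in B_{>0}$ and every $n\geq 1$.
\end{defn}

The \emph{Minkowski scale} $\MM$ and the \emph{Todd scale} $\TT$ are
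given by the denominators
\[
M(n)=\prod_pp^{\sum_{i\geq0}\lfloor n/(p^i(p-1))\rfloor},\qquad
T(n)=\prod_pp^{\lfloor n/(p-1)\rfloor}.
\]
The ring $\TT$ is generated by the elements $h^{p-1}/p$. Since
$v_p(n!)\leq(n-1)/(p-1)$, we have
\begin{equation}\label{todd}
h^{n-1}/n!\in\TT\subset\MM,\qquad n\geq1 .
\end{equation}

\begin{lemma}\label{smallest}
The scale $\MM$ is the smallest crystalline scale.
\end{lemma}

\begin{proof}
Fix $p$ and $m\geq1$, and put $a=\lfloor m/(p-1)\rfloor$. Then
$v_p(M(m))=v_p(p^aa!)=v_p((pa)!)$. This shows that $\MM$ is a ring.
Moreover, $v_p(n!M(m)^n)\leq v_p(M(mn))$. For $a\geq1$ this holds
because $n!\,((pa)!)^n$ divides $(pan)!$, and for $a=0$ because
$v_p(n!)\leq\lfloor n/(p-1)\rfloor$. Thus $\MM$ is crystalline.
Conversely, a crystalline scale contains
$h^{m-a(p-1)}(h^{p-1}/p)^a/a!=h^m/(p^aa!)$ for every $p$.
\end{proof}

\subsection{Definitions.}
It is convenient to treat formal and numerical values of $h$ together.

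\begin{defn}
A \emph{base} is a commutative ring $R$, complete with respect to ideals
$R=F^0\supset F^1=I\supset F^2\supset\cdots$ such that
$F^mF^n\subset F^{m+n}$, together with an element $h\in I$. A
\emph{crystalline base} carries in addition divided powers $\gamma_m$
on $I$ such that $\gamma_m(F^n)\subset F^{m+n-1}$ for $m,n\geq1$, and a
divided power homomorphism $(\MM,\MM_{>0})\to(R,I)$, $h\mapsto h$, under
which $h^n/M(n)$ tends to $0$.
\end{defn}

We write $R_n=R/F^{n+1}$ and $\gr^n=F^n/F^{n+1}$. The main example is
$R=k[[h]]_B$, filtered by degree. It is a crystalline base if $B$ is a
crystalline scale. Here is another one.

\begin{exa}\label{dvr}
Let $\oo$ be a complete discrete valuation ring of characteristic $0$
with residue field $\kappa$ of characteristic $p$, and normalize the
valuation by $v(p)=1$. Let $I\neq0$ be an ideal with $v(I)>1/(p-1)$
which contains $h$ and $h^{p-1}/p$. Such an ideal exists exactly when
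\[
v(h)>p/(p-1)^2 .
\]
For a small $\eps>0$ and $n\geq1$, let $F^n$ consist of the elements of
valuation at least $v(I)+(n-1)\eps$. This makes $\oo$ a crystalline
base, and each $\gr^n$, $n\geq1$, is $0$ or $\kappa$. For odd $p$ one can
take $\oo=\Z_p$, $h=p$, $I=(p)$.
\end{exa}

Since $h$ may be a zero divisor, the bracket has to be part of the data.
As in \cite{BK2}, a \emph{quantized algebra} over $R$ is an associative
unital $R$-algebra with an $R$-bilinear Lie bracket which is a derivation
in each variable and satisfies $ab-ba=h\{a,b\}$.

\begin{defn}
Let $X$ be a symplectic manifold over a base $R$, and let
$X_0=X\otimes R_0$. A \emph{quantization} $\D$ of $X$ is a system of
sheaves $\D_n$, $n\geq0$, of flat quantized $R_n$-algebras on $X_0$,
with isomorphisms $\D_n/F^n\D_n\cong\D_{n-1}$ and a Poisson isomorphism
$\D_0\cong\calo_{X_0}$.
\end{defn}

By the local criterion, flatness amounts to the equalities
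$F^n\D_n=\gr^n\otimes\calo_{X_0}$. If $X$ is a symplectic manifold over a
ring $k$, a \emph{$B$-quantization} of $X$ is a quantization of
$X\otimes_kk[[h]]_B$. We denote the set of their isomorphism classes by
$Q_B(X,\Omega)$. For $k\supset\Q$, or for $B=\Z[h]$, the bracket is
determined by the commutator, and these are the usual quantizations over
$k[[h]]$.

\subsection{Statements.}
The main result is the following.

\begin{theorem}\label{main}
Let $B$ be a crystalline scale, for instance $B=\MM$. For every
commutative ring $k$ and every symplectic manifold $(X,\Omega)$ over $k$
there is a natural period map
\[
\Per:Q_B(X,\Omega)\to[\Omega]+H^2_{DR}(X)[[h]]^+_B .
\]
It commutes with change of the ring $k$, and in characteristic $0$ it is
the period map of \cite{BK}. It has the following properties.
\begin{enumerate}
\item If $\rho^1$ is onto, then $\Per$ is injective.
\item If $\rho^2$ is onto, then $Q_B(X,\Omega)$ is not empty.
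\item If $X$ is admissible, then every retraction $P$ gives a bijection
\[
P\circ\Per:Q_B(X,\Omega)\overset{\sim}{\longrightarrow}
P([\Omega])+H^2_F(X)[[h]]^+_B .
\]
\end{enumerate}
\end{theorem}

Neither $k$ nor the cohomology of $X$ is assumed to be torsion-free. The
condition on $B$ cannot be weakened, and a single surface shows this.

\begin{theorem}\label{opt}
There is a symplectic surface $Y$ over $\Z$, with $H^i(Y,\calo_Y)=0$ for
$i>0$, which has the following property. Let $B$ be a scale such that for
every $B$-quantization of $Y$, the period of the induced quantization of
$Y_\Q$ lies in the image of $H^2_{DR}(Y)[[h]]_B$. Then $B$ is crystalline.

Thus Theorem~\ref{main} holds for a scale if and only if the scale is
crystalline, and in this case $M(n)$ divides $b_n$ for all $n$.
\end{theorem}

If one asks only for existence, one can do better in the two basic cases
of affine and projective manifolds.

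\begin{theorem}\label{exist}
Let $X$ be a symplectic manifold over a torsion-free ring $k$.
\begin{enumerate}
\item If $X$ is affine, then every quantization of $X_\Q$ whose period
lies in the image of $H^2_{DR}(X)[[h]]_\TT$ is induced by a
$\TT$-quantization of $X$. This applies to the canonical quantization,
the one with period $[\Omega]$. Conversely, if the canonical quantization
of the torus $\gm^2$ over $\Q$ is induced by a $B$-quantization over $\Z$,
then $B\supset\TT$.
\item If $X_\Q$ is admissible and $H^3_F(X)$ is torsion-free, then $X$ has
a quantization over $k[[h]]$. If $X$ is projective and $k$ is finitely
generated, these assumptions hold after inverting a positive integer.
\end{enumerate}
\end{theorem}

In particular, almost all reductions of a projective symplectic variety
over a number field can be quantized in the usual sense.

The last statement is the non-formal version of Theorem~\ref{main}. For
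$h\neq0$ it classifies the complete flat sheaves of associative
$\oo$-algebras which are commutative modulo $h$ and reduce modulo $I$, with
the bracket $(ab-ba)/h$, to the Poisson algebra $\calo_X/I$.

\begin{theorem}\label{padic}
Let $\oo$, $I$, $h$ be as in Example~\ref{dvr}. Let $X$ be a symplectic
manifold over $\oo$ with $p$-adic completion $\widehat X$, and let $Q(X)$
be the set of isomorphism classes of its quantizations. There is a natural
map $\per:Q(X)\to I\otimes H^2_{DR}(\widehat X)$ with the following
properties.
\begin{enumerate}
\item If $H^i(X_\kappa,\calo)=0$ for $i=1,2$, then $\per$ is bijective.
\item If $X$ is proper and all $H^i(X,\Omega^j_X)$ are torsion-free, then
$P\circ\per:Q(X)\to I\otimes H^2_F(X)$ is bijective for every linear
retraction $P$.
\end{enumerate}
\end{theorem}

Section~\ref{weyl} constructs the structure group, and
Section~\ref{jets} describes quantizations locally.
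Theorems~\ref{main} and~\ref{padic} are proved in Section~\ref{per}. All
of this rests on one integrality statement, whose proof is postponed to
Section~\ref{graphs}. Section~\ref{sharp} contains the proofs of
Theorems~\ref{opt} and~\ref{exist}, and Section~\ref{dis} says what is
left open.

\section{Preliminaries on the Weyl algebra.}\label{weyl}

\subsection{Divided powers.}
Let $z=(x_1,\dots,x_r,y_1,\dots,y_r)$, and let $V$ be the lattice spanned
by these variables. For an abelian group $L$, put
$W(L)=\prod_\nu L\cdot z^{[\nu]}$, where $\nu$ runs over multi-indices and
$z^{[\nu]}$ stands for $z^\nu/\nu!$. The \emph{order} of a series is its
order in $z$, and elements of $L\subset W(L)$ are called \emph{scalars}.

We will constantly use the Poincar\'e Lemma with divided powers: the de
Rham complex of $W(L)$ in the variables $z$ is a resolution of $L$, and
this holds degree by degree. Indeed, for one variable it follows from
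$\partial z^{[n]}=z^{[n-1]}$, and in general one takes tensor products.

Let $A$ be a crystalline base. For a matrix $\Pi$ over $A$, define a
product on $W(A)$ by
\[
f*_\Pi g=\exp\Big(h\sum\Pi_{ij}\partial'_i\partial''_j\Big)
f(z')g(z'')\Big|_{z'=z''=z}.
\]
Define $\{f,g\}$ by expanding $f*_\Pi g-g*_\Pi f$ and replacing $h^n/n!$
with $h^{n-1}/n!$. By \eqref{todd} this makes $W(A)$ a quantized algebra.
Unless stated otherwise we use the normal ordering
$\sum\partial'_{y_i}\partial''_{x_i}$ and write $*$, so that
$\{y_i,x_j\}=\delta_{ij}$. Modulo $I$ we obtain the usual product and
Poisson bracket.

For a symmetric matrix $Q$, put
$\Delta_Q=\frac12\sum Q_{ij}\partial_i\partial_j$. By the Leibniz rule,
the operator $e^{h\Delta_Q}$ takes $*_\Pi$ to $*_{\Pi+Q}$.

\subsection{Exponentials.}
Let $N(A)$ be the set of symbols $e^{S/h}$, where $S\in W(A)$ has all its
coefficients of order $\leq2$ in $I$. We want to multiply these symbols,
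and we first do so in the universal case.

Let $\Lambda$ be a torsion-free ring. Let $\UU$ be the completion of the
divided power algebra $\MM\otimes\Lambda\langle c_1,c_2,\dots\rangle$ with
respect to the total degree in $h$ and the $c_i$. It is a torsion-free
crystalline base. Any homomorphism $\Lambda\to A$ and any values
$c_i\in I$ extend uniquely to a continuous divided power homomorphism
$\UU\to A$ over $\MM$.

Give $z_i$, $h$, $c_i$ the \emph{weights} $1$, $2$, $3$, and complete
$\Lambda_\Q[h^{\pm1},c,z]$ with respect to weight. The resulting ring
contains $W(\UU)$, and the operations $*$ and $e^{h\Delta_Q}$ are defined
on it. If $S$ has weight $\geq3$, it also contains the ordinary
exponential $e^{S/h}$.

\begin{prop}\label{gauss}
Let the number of the variables $z$ be arbitrary. Let $Q$ be a symmetric
matrix over $\Lambda$, let $f\in W(\UU)$, and let $e^{S/h}\in N(\UU)$ with
$S$ of weight $\geq3$. Then
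\[
e^{h\Delta_Q}e^{S/h}=e^{S'/h},\qquad
e^{h\Delta_Q}(fe^{S/h})=f'e^{S'/h},
\]
where $S'$ has weight $\geq3$, $e^{S'/h}\in N(\UU)$ and $f'\in W(\UU)$.
\end{prop}

The proof is in Section~\ref{graphs}. We draw three consequences.

First, the star product is an operator $e^{h\Delta_Q}$ in the doubled
variables $(z',z'')$, with $Q$ integral, followed by restriction to the
diagonal. So the symbols in the Proposition are closed under $*$. They
form a group. Indeed, if $e^{S/h}*e^{T/h}=e^{S'/h}$, then subtracting from
$T$ the lowest weight component of $S'$ raises the weight of $S'$, and
repeating this gives the inverse.

Second, for $g=e^{S/h}$ and $f\in W(\UU)$, the series
\[
g(f)=g*f*g^{-1},\qquad \mu(g)=h\,dg*g^{-1}=(dS\cdot e^{S/h})*g^{-1}
\]
are integral. Here $d$ differentiates the coefficients, with $dh=0$, so
that $\mu(g)$ is a $\UU$-linear expression in the coefficients of $dS$.

Third, let $s\in Sp(\Lambda)$ be an automorphism of $\Lambda\otimes V$
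preserving the bracket. It extends uniquely to an automorphism of the
rational Weyl algebra. This automorphism is the linear substitution $s$
followed by an operator $e^{h\Delta_Q}$ which restores the normal
ordering, with $Q$ defined over $\Lambda$. Hence it preserves both
$W(\UU)$ and our group. The Lie algebra of the group scheme $Sp$ is
identified with the span of the $z^{[\nu]}$, $|\nu|=2$, with $x_iy_i$
replaced by $x_iy_i+h/2$. We let $\mu(s)$ be the form with values in this
span which corresponds to $ds\,s^{-1}$.

\subsection{The structure group.}
Apply the above to generic series $S$, whose coefficients of order $\leq2$
are among the $c_i$ and whose other coefficients are polynomial variables
in $\Lambda$, and to generic elements of $Sp$. Specializing along
$\UU\to A$, we obtain for every crystalline base $A$ a group $N(A)$ and an
action of $G(A)=N(A)\rtimes Sp(A)$ on the quantized $A$-algebra $W(A)$.
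The axioms hold because they hold over $\UU\otimes\Q$, and everything is
functorial in $A$.

Assume now that $A$ is the completed ring of functions on an affine
manifold over a crystalline base $R$, with completed modules of forms
$\Omega^i$. Divided powers extend to flat algebras \cite[\S3]{BO}, so $A$
is a crystalline base, and $d\gamma_m(a)=\gamma_{m-1}(a)\,da$. We obtain
forms $\mu(g)\in W(\Omega^1)$ for $g\in G(A)$, with
$\mu(gg')=\mu(g)+g(\mu(g'))$. For $\alpha\in W(\Omega^1)$ put
\begin{gather*}
\nabla_\alpha=d+\{\alpha,-\},\qquad g\cdot\alpha=g(\alpha)-\mu(g),\\
K(\alpha)(\xi,\eta)=d\alpha(\xi,\eta)+\{\alpha(\xi),\alpha(\eta)\}.
\end{gather*}
The Jacobi identity gives $\nabla_\alpha^2=\{K(\alpha),-\}$ and
$\nabla_\alpha K(\alpha)=0$.

\begin{lemma}\label{group}\mbox{}
\begin{enumerate}
\item The formula $g\cdot\alpha$ defines an action of $G(A)$. We have
$g\nabla_\alpha g^{-1}=\nabla_{g\cdot\alpha}$ and
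$K(g\cdot\alpha)=g(K(\alpha))$.
\item For a scalar $c\in I$, the element $e^{c/h}$ is central and acts
trivially on $W(A)$. We have $e^{c/h}e^{S/h}=e^{(c+S)/h}$ and
$\mu(e^{c/h})=dc$.
\item Let $f,f'\in W(F^n)$, $n\geq1$. Then modulo $F^{n+1}$,
\begin{align*}
e^{f/h}e^{f'/h}&\equiv e^{(f+f')/h},& ge^{f/h}g^{-1}&\equiv e^{g(f)/h},\\
e^{f/h}(w)&\equiv w+\{f,w\},& e^{f/h}\cdot\alpha&\equiv\alpha-\nabla_\alpha f .
\end{align*}
\item Modulo $I$, the group $G$ preserves constant terms, $Sp$ acts by linear
substitutions, and $\mu(g)$ has order $\geq2$. If $S\in W(A/I)$ has lowest
term $f$ of order $m\geq3$, then $e^{S/h}(w)-w-\{f,w\}$ has order $\geq m$,
and multiplication by $e^{S/h}$ changes exponents only in orders $\geq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take for $\Lambda$ a polynomial ring over the coordinate ring of a power of
$Sp$. Since $Sp$ is smooth over $\Z$, the divided power de Rham complex of
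$\UU$ is torsion-free. It maps to the de Rham complex of $A$. So (i) and (ii)
may be checked over $\Q$, where they are the usual identities for the
connection $d+\alpha/h$.

For (iii), take all the coefficients of $f$ and $f'$ among the variables
$c_i$. Divided power monomials of degree $\geq2$ in these coefficients are
sent to $F^{n+1}$. The linear terms are computed over $\Q$ from
$e^{f/h}=1+f/h+\cdots$.

For (iv), note that weight equals order modulo $I$. If $S$ is generic of
order $m$, then $e^{S/h}=1+f/h$ up to weight $\geq m-1$. All the claims
follow by counting weights.
\end{proof}

\section{Quantization via jets.}\label{jets}

Fix a crystalline base $R$ and a symplectic manifold $X$ of dimension $2r$
over $R$. Put $\calo_n=\calo_X/F^{n+1}\calo_X$. From now on $\calo$ and
$\Omega^i$ denote the completed sheaves on $X_0$.

\subsection{Frames.}
A \emph{chart} is an affine open $U\subset X_0$ with \'etale coordinates
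$t_1,\dots,t_{2r}$ and a trivialization $e:\Omega^1\cong\calo\otimes V$ on
$U$ such that $\{e(da),e(db)\}=\{a,b\}$. Charts cover $X_0$. We write
$N(U)=N(\calo(U))$.

\begin{defn}
A \emph{frame} of a quantization $\D$ on a chart $U$ is a compatible system
$\phi$ of homomorphisms $\phi_n:\D_n\to W(\calo_n)$ of sheaves of quantized
$R$-algebras on $U$ such that
\begin{equation}\label{lead}
\phi_0(a)=a+e(da)+(\text{order}\geq2).
\end{equation}
\end{defn}

\begin{lemma}\label{poi}
Let $\phi_0:\calo_0\to W(\calo_0)$ be a Poisson homomorphism on $U$
satisfying \eqref{lead}, and let $L$ be an $R_0$-module. Consider the
complex of alternating multiderivations of $\calo_0$ with values in
$W(\calo_0\otimes L)$ along $\phi_0$, with the Chevalley--Eilenberg
differential. Its $H^0$ consists of the scalars, and its higher cohomology
vanishes.
\end{lemma}

\begin{proof}
Put $H_a=\{\phi_0(a),-\}$. This is a vector field in the variables $z$, and
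$a\mapsto H_a$ is both a derivation and a Lie algebra map. By \eqref{lead},
the fields $H_{t_i}$ form a basis of $\bigoplus W(\calo_0)\partial_i$. So
evaluation of forms on the fields $H_a$ identifies the de Rham complex in $z$
with our complex. The differentials agree by Cartan's formula, and the
Poincar\'e Lemma applies.
\end{proof}

\begin{prop}\label{frames}
Every quantization has a frame on every chart $U$. The group $N(U)$ acts
transitively on the frames, and the stabilizer of a frame consists of the
elements $e^{c/h}$ with $c$ scalar.
\end{prop}

\begin{proof}
We begin with $\phi_0$. By \'etaleness, an algebra homomorphism satisfying
\eqref{lead} is given by an arbitrary choice of the terms of order $\geq2$
in the $\phi_0(t_i)$. Its defect
$\beta(a,b)=\{\phi_0a,\phi_0b\}-\phi_0\{a,b\}$ is an alternating
biderivation of some order $m\geq1$. The Jacobi identity gives
\[
\sum_{\text{cyclic}}\big(\{\phi_0a,\beta(b,c)\}+\beta(a,\{b,c\})\big)=0 .
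\]
View the lowest term $\beta_m$ as an alternating form on $V$ by means of
$e$, and identify $v\in V$ with the constant vector field $\{v,-\}$. The part
of order $m-1$ of the identity says that $\beta_m$ is a closed $2$-form in
$z$. Hence $\beta_m(v,w)=\{\tau v,w\}+\{v,\tau w\}$, where $\tau$ takes values
of order $m+1$. Subtracting $\tau(e\,dt_i)$ from $\phi_0(t_i)$ raises the order
of the defect. In the limit we get a Poisson homomorphism.

Suppose that two such homomorphisms first differ in order $m\geq2$. The
leading term of the difference is a closed $1$-form, so it equals $\{f,-\}$
for some $f$ of order $m+1$. By Lemma~\ref{group}(iv), the element $e^{f/h}$
removes this term, and the product of the successive corrections converges.
The same lemma shows that $N(\calo_0(U))$ acts freely, because
$\{f,V\}\neq0$ when $f$ is not scalar.

Now let $\phi_{n-1}$ be given, $n\geq1$. The sheaf
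$\mathcal P=\D_n\times_{W(\calo_{n-1})}W(\calo_n)$ is an extension of $\D_n$ by
$\mathcal K=W(\calo_0\otimes\gr^n)$. The ideal $\mathcal K$ is killed by $I$,
and both operations vanish on it. Since $\D_n$ is flat, we have an exact
sequence
\[
0\to\mathcal K\to\mathcal P/I\mathcal P\to\calo_0\to0,
\]
and $\mathcal P$ is its pullback to $\D_n$. The middle term is a commutative
Poisson algebra, because $h\in I$. Thus liftings $\phi_n$ correspond to
Poisson sections of this sequence. Lifting the $t_i$ gives a section which
is an algebra map. Its defect is a $2$-cocycle in the complex of
Lemma~\ref{poi}, so adding a derivation makes the section Poisson.

Two liftings differ by a $1$-cocycle. By Lemma~\ref{poi}, it is
$\{f,\phi_0(-)\}$ for some $f\in\mathcal K(U)$, unique up to a scalar. By
Lemma~\ref{group}(ii),(iii), induction on $n$ gives transitivity and the
description of the stabilizer.
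\end{proof}

\subsection{Connections.}
Call a form $\alpha\in W(\Omega^1(U))$ \emph{normalized} if
\[
\alpha(\xi_a)\equiv-e(da)+(\text{order}\geq2)\pmod I .
\]
Then the constant term of $K(\alpha)$ is $\Omega$ modulo $I$. A
\emph{Fedosov connection} is a normalized form $\alpha$ with scalar
$K(\alpha)$.

\begin{lemma}\label{flat}
Let $\alpha$ be a Fedosov connection.
\begin{enumerate}
\item For every $R_0$-module $L$, taking the constant term in degree $0$
gives a quasi-isomorphism
$(W(\Omega^\bullet\otimes L),\nabla_\alpha)\to\calo_0\otimes L$ on sections
over any affine open subset of $U$.
\item The sheaves $\D_n(\alpha)$ of flat sections of $W(\calo_n)$ form a
quantization of $U$, and the embedding is a frame.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $e^{-1}(z_i)$ with $dz_i$. Modulo $I$ we have
$\nabla_\alpha=-\delta+\nabla'$, where $\delta$ is the de Rham differential in
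$z$, and $\nabla'$ does not lower the order. Filter the complex by the sum of
the order and the degree of a form. This filtration is complete, and the
associated graded differential is $-\delta$. So (i) follows from the
Poincar\'e Lemma. Applying (i) to $L=\gr^n$, we get exact sequences
\[
0\to\calo_0\otimes\gr^n\to\D_n(\alpha)\to\D_{n-1}(\alpha)\to0 .
\]
Modulo $I$, the flat section with constant term $a$ has linear term $e(da)$.
Hence $\D_0(\alpha)=\calo_0$ as a Poisson algebra, and (ii) follows.
\end{proof}

\begin{lemma}\label{conn}
For a frame $\phi$ of $\D$, there is a form $\alpha$ with
$\nabla_\alpha\circ\phi=0$, unique up to a scalar $1$-form. It can be chosen
normalized. It is then a Fedosov connection, and $\phi$ identifies $\D|_U$
with $\D(\alpha)$.
\end{lemma}

\begin{proof}
Let $\theta:\D\to W(\calo)$ be an $R$-linear derivation along $\phi$ for both
operations, given compatibly at all levels. If it takes values in $F^n$, then
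modulo $F^{n+1}$ it factors through $\calo_0$ and is a $1$-cocycle of
Lemma~\ref{poi}. By induction on $n$, we get $\theta=\{f,\phi(-)\}$, with $f$
unique up to a scalar.

Apply this to $\theta=\xi\circ\phi$, where $\xi$ runs over a basis of vector
fields on $U$ acting on the coefficients. This gives $\alpha$, and we may
take its constant term to be zero. The constant term of the equation
$\nabla_\alpha\phi_0=0$ says that $\alpha$ is normalized. Since
$\{K(\alpha),\phi(-)\}=0$, the form $K(\alpha)$ is scalar. Finally,
$\phi:\D\to\D(\alpha)$ is an isomorphism on the associated graded sheaves.
\end{proof}

\section{The period map.}\label{per}

\subsection{Definition.}
Choose a finite ordered cover of $X_0$ by charts $U_i$, and put
$s_{ij}=e_ie_j^{-1}\in Sp(\calo(U_{ij}))$. Let $C^\bullet$ be the total \v Cech
complex of $\Omega^\bullet$, with differential $D=\check\delta+(-1)^qd$ in
\v Cech degree $q$. Then $F^nC^\bullet$ computes $H^\bullet(X,F^n\Omega^\bullet)$.

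A \emph{system} $\xx$ consists of normalized forms $\alpha_i$ on the $U_i$ and
elements $g_{ij}\in N(U_{ij})s_{ij}$, $i<j$. Write
$g_{ij}g_{jl}g_{il}^{-1}=e^{S_{ijl}/h}$, and put
\[
\Theta(\xx)=\big(K(\alpha_i),\ \ g_{ij}\cdot\alpha_j-\alpha_i,\ \ S_{ijl}\big).
\]
We call $\xx$ a \emph{Fedosov system} if all the components of $\Theta(\xx)$
are scalar. Every system satisfies the four identities
\begin{equation}\label{bianchi}
\begin{aligned}
\nabla_{\alpha_i}K(\alpha_i)&=0,&
K(g_{ij}\cdot\alpha_j)&=g_{ij}(K(\alpha_j)),\\
g_{ij}\cdot(g_{jl}\cdot\alpha_l)&=e^{S_{ijl}/h}\cdot(g_{il}\cdot\alpha_l),&
\quad(g_{ij}g_{jl})g_{lm}&=g_{ij}(g_{jl}g_{lm}).
\end{aligned}
\end{equation}
For a Fedosov system with $\Theta(\xx)=(\omega,\lambda,c)$, they read
\[
d\omega=0,\qquad\check\delta\omega=d\lambda,\qquad
\check\delta\lambda=-dc,\qquad\check\delta c=0 .
\]
So $\Theta(\xx)$ is a cocycle. By Lemma~\ref{group}(iv), it lies in
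$\Omega+F^1C^2$.

There are two operations on Fedosov systems. A \emph{gauge transformation}
$g_i\in N(U_i)$ replaces $\xx$ with $(g_i\cdot\alpha_i,\ g_ig_{ij}g_j^{-1})$, and
does not change $\Theta$. The \emph{shift} by a cochain
$b=(a_i,f_{ij})\in F^1C^1$ replaces $\xx$ with
\begin{equation}\label{shift}
\xx+b=\big(\alpha_i+a_i,\ e^{f_{ij}/h}g_{ij}\big),
\end{equation}
and adds $Db$ to $\Theta$. The two operations commute.

Given a Fedosov system, the $g_{ij}$ glue the sheaves $\D(\alpha_i)$ to a
quantization. Neither operation changes its isomorphism class. Conversely,
given a quantization $\D$, choose frames $\phi_i$, their connections
$\alpha_i$, and $g_{ij}$ with $\phi_i=g_{ij}\phi_j$. By
Proposition~\ref{frames} and Lemma~\ref{conn}, this is a Fedosov system $\xx$
for $\D$, and it is unique up to the two operations. We put
\[
\per(\D)=[\Theta(\xx)-\Omega]\in H^2(X,F^1\Omega^\bullet).
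\]
This class does not depend on the charts, since a system on the union of two
covers restricts to each of them. It commutes with restriction to open
subsets and with change of the crystalline base.

\subsection{Obstructions.}
Fix a Fedosov system modulo $I$. One exists, and it is unique up to gauge, by
the above applied to the base $R_0$ and to $\D=\calo_0$. It glues the complexes
$(W(\Omega^\bullet\otimes\gr^n),\nabla_{\alpha_i})$ to a complex of sheaves on
$X_0$. Let $J^\bullet_n$ be its total \v Cech complex. By Lemma~\ref{flat}(i),
\[
H^i(J_n^\bullet)=H^i(X_0,\calo_0\otimes\gr^n).
\]
The inclusion of scalars gives a map $F^nC^\bullet\to J_n^\bullet$, and on
cohomology this is the natural map
\[
\rho^i_n:H^i(X,F^n\Omega^\bullet)\to H^i(X_0,\calo_0\otimes\gr^n).
\]

\begin{lemma}\label{obs}
Let $\theta\in\Omega+F^1C^2$ be a cocycle, and let $\xx$ be a system which
lifts the fixed one and satisfies $\Theta(\xx)\equiv\theta$ modulo $F^n$,
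$n\geq1$. Then the following holds modulo $F^{n+1}$.
\begin{enumerate}
\item The difference $o=\Theta(\xx)-\theta$ is a cocycle in $J^2_n$.
\item The systems congruent to $\xx$ modulo $F^n$ are the systems $\xx+b$,
$b\in J^1_n$, defined by \eqref{shift}. We have
$\Theta(\xx+b)=\Theta(\xx)+Db$.
\item For $f\in J^0_n$, the gauge transformation $e^{f_i/h}$ takes $\xx$ to
$\xx-Df$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $o=(o^0,o^1,o^2)$ according to the \v Cech degree. Substitute
$\Theta(\xx)=\theta+o$ into \eqref{bianchi} and use Lemma~\ref{group}(ii),(iii).
The terms coming from $\theta$ cancel, since $D\theta=0$. What remains is
\[
\nabla o^0=0,\qquad\check\delta o^0=\nabla o^1,\qquad
\check\delta o^1=-\nabla o^2,\qquad\check\delta o^2=0,
\]
which is (i). By the same lemma, passing to $\xx+b$ adds to the three
components of $\Theta$ the terms
\[
\nabla a_i,\qquad g_{ij}(a_j)-a_i-\nabla f_{ij},\qquad
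f_{ij}+g_{ij}(f_{jl})-f_{il}.
\]
This is (ii). The gauge transformation in (iii) gives $a_i=-\nabla f_i$ and
$f_{ij}=f_i-g_{ij}(f_j)$.
\end{proof}

We can now state the classification over a general crystalline base.

\begin{theorem}\label{general}\mbox{}
\begin{enumerate}
\item If $\rho^1_n$ is onto for all $n\geq1$, then $\per$ is injective on
isomorphism classes.
\item Assume that $\rho^2_n$ is onto for all $n\geq1$. For every
$\tau\in H^2(X_0,\calo_0\otimes\gr^n)$, choose a cocycle
$\sigma_n(\tau)\in F^nC^2$ which maps to $\tau$. Then for every
$a\in H^2(X,F^1\Omega^\bullet)$ there is a sequence $\tau_1,\tau_2,\dots$ such
that $a+[\sum_n\sigma_n(\tau_n)]$ lies in the image of $\per$.
\item If both assumptions hold, then this sequence is unique.
\end{enumerate}
\end{theorem}

\begin{proof}
We start with (ii). Let $\theta_1-\Omega$ be a cocycle representing $a$, and
let $\xx$ be any lifting of the fixed system. Suppose that
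$\Theta(\xx)\equiv\theta_n$ modulo $F^n$. Let $\tau_n$ be the class of the
cocycle $o$ of Lemma~\ref{obs}, and put $\theta_{n+1}=\theta_n+\sigma_n(\tau_n)$.
Then $\Theta(\xx)-\theta_{n+1}$ is a coboundary in $J_n^\bullet$. By
Lemma~\ref{obs}(ii), we can change $\xx$ by terms in $F^n$ so that
$\Theta(\xx)\equiv\theta_{n+1}$ modulo $F^{n+1}$. The limit is the required
Fedosov system.

Now assume that the maps $\rho^1_n$ are onto. Let $\xx$, $\xx'$ be Fedosov
systems with $\Theta(\xx)\equiv\Theta(\xx')$ modulo $F^m$, where
$1\leq m\leq\infty$ and $F^\infty=0$. We claim that a gauge transformation and a
shift by a cocycle make $\xx\equiv\xx'$ modulo $F^m$. We know this modulo $F^1$.
Suppose that $\xx\equiv\xx'$ modulo $F^n$, $n<m$. By Lemma~\ref{obs}(ii), we have
$\xx'\equiv\xx+b$ modulo $F^{n+1}$, with $Db=0$. Since $\rho^1_n$ is onto,
$b=b'-Df$, where $b'$ comes from a cocycle in $F^nC^1$. Shift $\xx$ by this
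cocycle and apply $e^{f_i/h}$. This does not change $\Theta(\xx)$, and it gives
the congruence modulo $F^{n+1}$. For $m=\infty$ the corrections converge, so
the claim is proved.

If two quantizations have the same period, then after a shift their systems
have the same cocycle $\Theta$. The claim with $m=\infty$ gives (i).

For (iii), let $\tau$, $\tau'$ be two sequences which agree in the indices
less than $m$. After shifts, we have Fedosov systems with cocycles
$\theta_1+\sum\sigma_n(\tau_n)$ and $\theta_1+\sum\sigma_n(\tau_n')$. By the claim
we may assume that they are congruent modulo $F^m$. By Lemma~\ref{obs}(ii), the
difference $\sigma_m(\tau_m)-\sigma_m(\tau'_m)$ is then a coboundary in
$J_m^\bullet$. Hence $\tau_m=\tau'_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $R=k[[h]]_B$, and choose the charts over $k$. The complex $F^nC^\bullet$ is
the product of copies of the \v Cech--de Rham complex of $X/k$, one for each
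degree $\geq n$. So $H^2(X,F^1\Omega^\bullet)=H^2_{DR}(X)[[h]]^+_B$, and
$\rho^i_n$ is onto if and only if $\rho^i$ is. Put $\Per=[\Omega]+\per$.

In characteristic $0$, the frames are local sections of the torsor attached
to $\D$ in \cite[\S3.2]{BK}. A Fedosov system lifts its connection and its
transition functions to the central extension by scalars. Thus $\Theta$ is the
\v Cech cocycle of the obstruction class which defines the period in
\cite[Definition 4.1]{BK}.

Claims (i) and (ii) are contained in Theorem~\ref{general}. For (iii), note
that $\rho^2$ maps $P^{-1}(0)$ bijectively onto $H^2(X,\calo_X)$. Let $\sigma_n$
take values in cocycles of degree $n$ in $h$ which represent the classes in
$P^{-1}(0)$. For $a\in H^2_F(X)[[h]]_B^+$, the classes
$a+[\sum\sigma_n(\tau_n)]$ run bijectively over $P^{-1}(a)$. By
Theorem~\ref{general}, exactly one of them lies in the image of $\per$, and it
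comes from exactly one quantization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{padic}]
Here $H^i(X,F^n\Omega^\bullet)=F^n\otimes H^i_{DR}(\widehat X)$. In case (i) the
targets of the maps $\rho^1_n$, $\rho^2_n$ vanish, and Theorem~\ref{general}
applies at once.

In case (ii), completion does not change the cohomology. The Hodge spectral
sequence degenerates, since it does so rationally and its terms have no
torsion. Moreover, $H^i(X,\calo_X)\otimes\kappa=H^i(X_\kappa,\calo)$. Hence all
the $\rho^i_n$ are onto. The kernel of $P$ is a free module which maps
isomorphically to $H^2(X,\calo_X)$. Represent a basis of it by cocycles, and
choose the $\sigma_n$ with values in their span. Then the sums
$\sum\sigma_n(\tau_n)$ run bijectively over $I\otimes\operatorname{Ker}P$, and
we conclude as before.
\end{proof}

\section{Graphs.}\label{graphs}

It remains to prove Proposition~\ref{gauss}. We use Minkowski's theorem
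\cite{M}: \emph{the order of a finite subgroup of $GL_n(\Z)$ divides $M(n)$}.
Graphs are finite and may have loops and multiple edges, and automorphisms act
on half-edges. The next lemma is a form of a fact well known in the study of
automorphisms of free groups, see \cite{Z}.

\begin{lemma}\label{faithful}
Let $\sigma$ be an automorphism of a connected graph $\Gamma$. If $\sigma$ fixes
all the vertices of valence $\leq2$ and acts trivially on $H_1(\Gamma,\Z)$, then
$\sigma$ is trivial.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has an edge. Attach a new loop, fixed by $\sigma$, to
every vertex of valence $\leq2$. Then all valences are at least $3$.

An embedded oriented cycle $Z$ is determined by its homology class, so $\sigma$
acts on it by a rotation. Let $\Gamma'$ be a connected component of the
topological complement of $Z$. If $\Gamma'$ is attached to $Z$ by at least two
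half-edges, then some embedded cycle meets $Z$ in a point or in a proper closed
arc. If it is attached by only one half-edge, then $\Gamma'$ contains a cycle, so
$\sigma$ preserves $\Gamma'$ and its point of attachment. In both cases the
rotation preserves a point or a proper arc, so it is trivial.

An edge which lies on no cycle separates $\Gamma$. Both parts contain cycles,
hence fixed vertices. The edges which separate two given vertices are
naturally oriented and linearly ordered. So $\sigma$ fixes these edges as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gauss}]
Write $S=\sum S_\nu z^{[\nu]}$, and similarly for the other series. The operator
$e^{h\Delta_Q}$ preserves weight. So $S'$ and $f'$ are well defined over $\Q$, and
$S'$ has weight $\geq3$.

Consider connected graphs $\Gamma$ with $|\nu|$ numbered legs, in which every
half-edge is coloured by one of the variables $z_i$. The colours of the legs are
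fixed once and for all, with multiplicities $\nu$. The \emph{type} $\nu(u)$ of a
vertex $u$ is the multi-index which counts the colours at $u$, legs included.
Wick's formula (see e.g. \cite{Fi}) gives
\begin{equation}\label{wick}
S'_\nu=\sum_\Gamma\frac{h^{g(\Gamma)}}{|\Aut\Gamma|}
\prod_{\text{vertices}}S_{\nu(u)}\prod_{\text{edges}}Q_{ij}.
\end{equation}
The sum is over isomorphism classes, $i$ and $j$ are the colours of the two halves
of an edge, and automorphisms preserve the colours and fix the legs. Each edge
contributes $h$, each vertex contributes $h^{-1}$, and $S'$ is $h$ times a
logarithm. So the exponent $g(\Gamma)$ is the first Betti number. The coefficient
$f'_\nu$ is given by the same sum over graphs with one distinguished vertex, which
carries $f_{\nu(u)}$ in place of $S_{\nu(u)}$.

Fix a graph in either sum. For $|\lambda|\leq2$, let $m_\lambda$ be the number of
its undistinguished vertices of type $\lambda$. The group $\Aut\Gamma$ permutes the
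vertices of each type. The kernel of its action on those with $|\lambda|\leq2$ also
fixes the distinguished vertex and all the vertices with legs. Apply
Lemma~\ref{faithful} to $\Gamma$ with the legs removed. It shows that this kernel
embeds into $GL_{g(\Gamma)}(\Z)$. Therefore
\[
|\Aut\Gamma|\quad\text{divides}\quad M(g(\Gamma))\prod_{|\lambda|\leq2}m_\lambda!\,.
\]
It follows that the term of $\Gamma$ is a $\UU$-multiple of
\[
\frac{h^{g(\Gamma)}}{M(g(\Gamma))}\prod_{|\lambda|\leq2}\gamma_{m_\lambda}(S_\lambda).
\]
This is an element of $\UU$ of degree at least $g(\Gamma)+\sum m_\lambda$. Since
\[
\sum_u(|\nu(u)|-2)=2g(\Gamma)-2+|\nu|,
\]
there are only finitely many graphs with $\nu$ fixed and $g(\Gamma)+\sum m_\lambda$
bounded. So both sums converge in $\UU$. Finally, only trees with all valences
$\geq3$ contribute to \eqref{wick} in degree $0$, and such a tree has at least three
legs. Thus $e^{S'/h}\in N(\UU)$.
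\end{proof}

\section{Exact denominators.}\label{sharp}

\subsection{A surface.}
We prove Theorem~\ref{opt}. Let $Y$ be glued from two charts
\[
Y_i=\Spec\Z[u_i,v_i,w_i^{-1}],\qquad w_i=1+u_iv_i,\qquad i=1,2,
\]
by the equations $v_2=u_1^{-1}$, $w_2=w_1$. Write $u=u_1$, $w=w_1$. Then $Y$ is the
open subset $w\neq0$ in $T^*\PP^1$, so $H^i(Y,\calo_Y)=0$ for $i>0$. It contains the
zero section $\PP^1$. The intersection $Y_1\cap Y_2$ is the torus $\gm^2$ with
coordinates $u$, $w$. The form
\[
\Omega=\frac{dw}{w}\wedge\frac{du}{u}=\frac{dv_i\wedge du_i}{w_i}
\]
is symplectic on $Y$. There are two homomorphisms $H^2_{DR}(Y)\to\Z$. The
\emph{residue} is the coefficient of $\Omega$ in the Laurent expansion on the torus,
and the \emph{degree} is the restriction to $\PP^1$.

Put $q=1+h$. The $\Z[h]$-algebra with generators $u_i$, $v_i$ and relation
$v_iu_i-qu_iv_i=h$ has the basis $u_i^av_i^b$. By Ore localization (see
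\cite[\S1.3]{BK}), it defines a quantization of $Y_i$ over $\Z[[h]]$, hence a
$B$-quantization for every $B$. We have $w_iu_i=qu_iw_i$ and $v_iw_i=qw_iv_i$. So
both quantizations restrict to the quantum torus $wu=quw$. For every
$c\in1+\Z[[h]]_B^+$, the equations $v_2=u_1^{-1}$, $w_2=cw_1$ glue them to a
$B$-quantization $\D_c$ of $Y$.

We compute the periods over $\Q$. Put $\ell=h^{-1}\log(1+h)$. On the torus we have the
following frame, connection and curvature:
\[
\phi(u)=ue^{x},\quad\phi(w)=we^{\ell y},\qquad
\alpha=\ell^{-1}x\,\frac{dw}{w}-y\,\frac{du}{u},\qquad K(\alpha)=\ell^{-1}\Omega .
\]
Hence the residue of $\Per(\D_c)$ is $\ell^{-1}$. Under the assumption of the Theorem,
$\ell^{-1}$ lies in $\Z[[h]]_B$, and then so does $\ell=\sum(-h)^n/(n+1)$. Thus
$h^{p-1}/p\in B$ for all $p$.

In the frame $\phi$, the automorphism $w\mapsto cw$ is given by $g=e^{f/h}$ with
$f=-\ell^{-1}\log c\cdot x$. It translates $y$ by $\ell^{-1}\log c$, so
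\[
g\cdot\alpha=\alpha-\ell^{-1}\log c\,\frac{du}{u}.
\]
Choose a Fedosov system for $\D_1$ on the charts $Y_1$, $Y_2$, and write its first
frame on the torus as $\phi_1=g'\phi$, with $g'\in G$. To get a system for $\D_c$,
we keep the $\alpha_i$ and multiply $g_{12}$ on the left by $g'gg'^{-1}$. This adds
$-\ell^{-1}\log c\,du/u$ to the middle component of $\Theta$. The \v Cech cocycle
$du/u$ generates $H^2_{DR}(\PP^1)$. So the degrees of $\Per(\D_c)$ and $\Per(\D_1)$
differ by $\pm\ell^{-1}\log c$, and therefore $\log c\in\Z[[h]]_B$.

Take $c=1+t$, where $t\in B_m$, $m\geq1$. We see that $t^p/p\in B$ for every prime
$p$. The element $t^n/p^{v_p(n!)}$ is a product of iterates of the operation
$t\mapsto t^p/p$, according to the expansion of $n$ in base $p$. So it lies in $B$
for every $p$, and $t^n/n!\in B$. Thus $B$ is crystalline. The remaining claims follow
from Theorem~\ref{main} and Lemma~\ref{smallest}.\qed

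\subsection{Affine manifolds.}
We prove Theorem~\ref{exist}(i). On an affine manifold no gluing is needed, and Fedosov's
recursion \cite{F} uses only the denominators \eqref{todd}. Some care with the ordering
is required at the prime $2$.

Choose charts over $k$. Since $X$ is affine, the cocycle $\mu(s_{ij})$ is a coboundary.
So there are integral $\mathfrak{sp}$-valued forms $\alpha^0_i$ with
$s_{ij}\cdot\alpha^0_j=\alpha^0_i$. For the same reason, there is a bilinear form $\Pi$ on
$\Omega^1_X$ such that $\Pi-\Pi^t$ is the Poisson bivector. In the chart $U_i$ it differs
from the normal ordering by a symmetric matrix $Q_i$. Put
\[
\LL_i=e^{-h\Delta_{Q_i}}W\big(\calo_{U_i}[[h]]_\TT\big)\subset
W\big((\calo_{U_i}\otimes\Q)[[h]]\big).
\]
The operator $e^{h\Delta_{Q_i}}$ takes $*$ to $*_\Pi$, it takes $d$ to $d-h\Delta_{dQ_i}$,
and these operators turn the $s_{ij}$ into linear substitutions. So the $\LL_i$ glue to a
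sheaf $\LL$. By \eqref{todd}, it is closed under the product and the bracket. Since
$h/2\in\TT$, the sheaf $\LL_i$ is preserved by vector fields and contains $\mathfrak{sp}$.

Represent the given period by a closed form $\theta\in\Omega+\Omega^2(X)[[h]]^+_\TT$. We
look for $\alpha_i=\alpha^0_i+\beta$ with $K(\alpha_i)=\theta$, where $\beta$ is a global
section of $\Omega^1_X\otimes\LL$. Start with $\beta(\xi_a)=-e(da)$. Then $K(\alpha)-\theta$
is a global section of $\Omega^2_X\otimes\LL$ of some weight $m\geq1$. It is killed by
$\nabla_\alpha$, and $\nabla_\alpha+\delta$ does not lower the weight. So its lowest component
is $\delta$-closed. The operator $\delta$ is $\calo_X$-linear and $X$ is affine, so by the
Poincar\'e Lemma this component is $\delta\beta'$ for a global section $\beta'$ of weight
$m+1$. Adding $\beta'$ to $\beta$ raises the weight of $K(\alpha)-\theta$. In the limit,
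$K(\alpha)=\theta$.

By the proof of Lemma~\ref{flat}, the flat sections of $\LL$ form a $\TT$-quantization. Over
$\Q$ it has the Fedosov system $(\alpha_i,s_{ij})$, with $\Theta=(\theta,0,0)$. By
Theorem~\ref{main}(i), it induces the given quantization.

For the converse, assume that $h^{p-1}/p\notin B$. Then $b_m$ is prime to $p$ for all $m<p$.
So a $B$-quantization of the torus induces a quantization $\D$ over $\Z_{(p)}[h]/h^p$. Extend
scalars to the crystalline base $R=\Z_{(p)}[[h]]_\MM/F^p$. It has the basis
$1,h,\dots,h^{p-2},\eta$, where $\eta=h^{p-1}/p$. Since $\gamma_m=0$ on its ideal $I$ for
$m\geq p$, the quotient
\[
R/(p,h)=\FF_p[\eta]/\eta^2
\]
is again a crystalline base, and $\per$ commutes with passing to it. The map from
$\Z_{(p)}[h]/h^p$ to this quotient factors through $\FF_p$. So $\D$ becomes the constant
deformation, and the image in $\FF_p\cdot\eta$ of the residue of $\per(\D)$ does not depend on
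$\D$. For the quantization $wu=(1+h)uw$, the residue is $\ell^{-1}-1$. Its coefficient at
$h^{p-1}$ has $p$-adic valuation $-1$, so this image is not zero. Since $R$ is torsion-free,
no $B$-quantization of the torus has constant period over $\Q$.\qed

\subsection{Projective manifolds.}
We prove Theorem~\ref{exist}(ii). Let $L$ be an abelian group. A square-zero extension of the
Poisson algebra $\calo_X$ by the Poisson module $\calo_X\otimes L$ has a class in
$H^2(X,\Omega^{\geq1}_X\otimes L)$, and it splits if this class vanishes. Indeed, by smoothness
it has sections on affine open subsets which are algebra maps. Their defects $\beta_i$ and
their differences $\xi_{ij}$ are bivector and vector fields, and $\Omega$ turns them into a
\v Cech--de Rham cocycle.

Let $\D$ be a quantization over $k[h]/h^n$, $n\geq1$. We show that it extends to
$k[h]/h^{n+1}$. The cocycle of a Fedosov system for $\D_\Q$ lifts to the next order. So one step
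of the proof of Theorem~\ref{general}(ii) extends $\D_\Q$ to a quantization $\E$ over
$k_\Q[h]/h^{n+1}$. View $\E$ as a sheaf on $X$, and let $\D'\subset\E$ be the preimage of
$\D\subset\D_\Q$. It is an extension of $\D$ by $h^n\calo_X\otimes\Q$. Since $\D$ is flat, we
have $h\D'\cap h^n\E=h^n\calo_X$. Hence $\D'/h\D'$ is a square-zero Poisson extension of $\calo_X$
by $\calo_X\otimes\Q/\Z$. If it splits, then the preimage in $\D'$ of the image of a splitting
is the required extension of $\D$.

We may change $\E$ by any cocycle $(\beta_i,\xi_{ij})$ with rational coefficients: we add
$h^n\beta_i$ to the bracket and reglue by $1+h^n\xi_{ij}$. This changes the class of
$\D'/h\D'$ by the image of the cocycle under
\[
H^2(X,\Omega^{\geq1}_X\otimes\Q)\to H^2(X,\Omega^{\geq1}_X\otimes\Q/\Z).
\]
The cokernel of this map is the torsion of $H^3_F(X)$, which is zero. So the class can be
killed.

Finally, let $X$ be projective over a finitely generated ring. Then $X_\Q$ is admissible,
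because the Hodge spectral sequence of a smooth proper morphism degenerates in characteristic
$0$ \cite[Th\'eor\`eme 5.5]{D2}. The module $H^3_F(X)$ is finitely generated, so one integer
kills all its torsion.\qed

\section{Discussion.}\label{dis}

\subsection{}
The $p$-part of $M(n)$ is that of $p^aa!$, where $a=\lfloor n/(p-1)\rfloor$, and the two factors
have different origins. The factor $p^a$ is needed to define the bracket on jets with divided
powers, and it suffices to construct quantizations of affine manifolds. The factor $a!$ comes
from gluing. In the proof it arises from permutations of isomorphic pieces of a graph, and in
the example it arises from the logarithm of the gluing parameter.

\subsection{}
If $k$ has characteristic $p$, then $h^{p-1}=0$ in $k[[h]]_\MM$. So Theorem~\ref{main} does not
classify quantizations over $k[[h]]$ in this case, and it does not contain the results of
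\cite{BK2,BKTV}. Theorem~\ref{opt} shows that the period map of \cite{BK} has no integral
extension to $k[[h]]$, so a classification over that ring needs other invariants.

\subsection{}
We have not found the smallest scale over which every admissible manifold has at least one
quantization. Theorem~\ref{main} shows that $\MM$ is enough, and Theorem~\ref{exist} gives
smaller scales in two cases. There is a corresponding gap for numerical values of $h$. A
$\TT$-quantization can be specialized whenever $v(h)>1/(p-1)$, so affine manifolds over $\oo$
have quantizations in this whole range. We classify them only for $v(h)>p/(p-1)^2$.

\begin{thebibliography}{BKTV}

\bibitem[BK]{BK} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in algebraic
context}, Mosc. Math. J. \textbf{4} (2004), 559--592.

\bibitem[BK2]{BK2} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in positive
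characteristic}, J. Amer. Math. Soc. \textbf{21} (2008), 409--438.

\bibitem[BKTV]{BKTV} E. Bogdanova, D. Kubrak, R. Travkin and V. Vologodsky, \emph{The canonical
twistor quantization of symplectic varieties in characteristic $p$}, arXiv:2211.17261.

\bibitem[BO]{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton
University Press, 1978.

\bibitem[BV]{BV} E. Bogdanova and V. Vologodsky, \emph{On the Bezrukavnikov--Kaledin quantization
of symplectic varieties in characteristic $p$}, Compos. Math. \textbf{160} (2024).

\bibitem[CDF]{CDF} A. Cattaneo, B. Dherin and G. Felder, \emph{Formal symplectic groupoid},
Comm. Math. Phys. \textbf{253} (2005), 645--674.

\bibitem[D]{D} P. Deligne, \emph{D\'eformations de l'alg\`ebre des fonctions d'une vari\'et\'e
symplectique: comparaison entre Fedosov et De Wilde, Lecomte}, Selecta Math. \textbf{1} (1995),
667--697.

\bibitem[D2]{D2} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence
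de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968), 107--126.

\bibitem[DWL]{DWL} M. De Wilde and P. Lecomte, \emph{Existence of star-products and of formal
deformations of the Poisson Lie algebra of arbitrary symplectic manifolds}, Lett. Math. Phys.
\textbf{7} (1983), 487--496.

\bibitem[F]{F} B. Fedosov, \emph{A simple geometrical construction of deformation quantization},
J. Differential Geom. \textbf{40} (1994), 213--238.

\bibitem[Fi]{Fi} D. Fiorenza, \emph{Sums over graphs and integration over discrete groupoids},
arXiv:math/0211389.

\bibitem[M]{M} H. Minkowski, \emph{Zur Theorie der positiven quadratischen Formen}, J. Reine
Angew. Math. \textbf{101} (1887), 196--202.

\bibitem[NT]{NT} R. Nest and B. Tsygan, \emph{Deformations of symplectic Lie algebroids,
deformations of holomorphic symplectic structures, and index theorems}, Asian J. Math. \textbf{5}
(2001), 599--635.

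\bibitem[So]{So} Y. Soibelman, \emph{On non-commutative analytic spaces over non-archimedean
fields}, in: Homological mirror symmetry, Lecture Notes in Phys. \textbf{757}, Springer, 2009.

\bibitem[SV]{SV} A. Stewart and V. Vologodsky, \emph{On the center of the ring of differential
operators on a smooth variety over $\Z/p^n\Z$}, arXiv:1104.2858.

\bibitem[Z]{Z} B. Zimmermann, \emph{Finite groups of outer automorphisms of free groups}, Glasgow
Math. J. \textbf{38} (1996), 275--282.

\end{thebibliography}

\end{document}
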